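\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Exc}{Exc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[The strong geometric lemma for sets of finite perimeter]{The strong geometric lemma for sets of finite perimeter in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a strong geometric lemma with exponent $4$ for every set of locally finite perimeter in the first Heisenberg group. The constant is universal, flatness is measured in a supremum norm, and the upper bound is the excess of the set. It follows that the theorem of Chousionis, Li and Young on $L$--intrinsic Lipschitz graphs holds for $L_\infty$--based and bilateral $\beta$--numbers, with a best constant comparable to $L^2$ for small $L$. It also extends to sets with Condition~B that need not be Ahlfors regular. In place of corona decompositions, the proof uses an identity for Burgers' equation and an extremal argument.
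\end{abstract}

\maketitle

\section{Introduction}

A Lipschitz graph in $\R^n$ has a tangent plane almost everywhere, but this does not say how many scales one must pass through before the plane can be seen. That question is answered by the $\beta$--numbers of Jones \cite{Jones}, which measure the distance from a set to the nearest plane in a given ball. Dorronsoro's theorem \cite{Dor} implies that on a Lipschitz graph they satisfy a Carleson condition with exponent $2$. This \emph{strong geometric lemma} is one of the conditions by which David and Semmes characterize uniform rectifiability \cite{DS}.

In the Heisenberg groups $\HH_n$, the corresponding surfaces are the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano \cite{FSSC2}, and one approximates them by vertical planes \cite{CFO}. For a closed set $S$ in $\HH=\HH_1$ and $1\le t\le\infty$, put
\begin{align*}
\beta_{t,S}(p,r)&=\inf_V\Big\|\frac{d(\cdot,V)}{r}\Big\|_{L_t(S\cap B(p,r),\,r^{-3}\cH^3)},\\
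b\beta_S(p,r)&=\inf_V\frac1r\Big(\sup_{q\in S\cap B(p,r)}d(q,V)+\sup_{q\in V\cap B(p,r)}d(q,S)\Big),
\end{align*}
where $V$ runs over vertical planes and $\sup\emptyset=0$. On an Ahlfors $3$--regular set, $\beta_{t,S}\lesssim b\beta_S$ uniformly in $t$.

Chousionis, Li and Young showed that the strong geometric lemma holds with exponent $2$ in $\HH_n$ for $n\ge2$ \cite{CLY1}, and that it fails in $\HH$ for exponents in $[2,4)$ \cite{CLY2}. They then settled the endpoint, using the foliated corona decompositions of Naor and Young \cite{NY2}.

\begin{thm}[{\cite[Theorems 1.3 and 3.4]{CLY3}}]\label{thm:CLY}
If $\Gamma\subset\HH$ is an $L$--intrinsic Lipschitz graph, $p_0\in\Gamma$, $R>0$ and $1\le t\le4$, then
\[
\int_{\Gamma\cap B(p_0,R)}\int_0^R\beta_{t,\Gamma}(p,r)^4\,\frac{\mathrm{d}r}{r}\ud\cH^3(p)\lesssim_L R^3 .
\]
\end{thm}

They leave the optimal range of $t$ open and suggest that the estimate might hold for $t<6$. The dependence on $L$ is not determined. Theorem~\ref{thm:CLY} passes to Ahlfors regular sets with big pieces of intrinsic Lipschitz graphs by \cite{BHHLN}, and hence to Semmes surfaces by \cite{FOR}. To our knowledge, this is the largest class of surfaces for which the estimate was known. For arbitrary sets of finite perimeter there is the quantitative differentiation theory of Cheeger, Kleiner and Naor \cite{CKN}, which does not give the sharp exponent. See \cite{CFZ} for recent results on graphs of low dimension.

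In this paper we remove the structural hypotheses, obtain the whole range of $t$, and find the order of the best constant. For a measurable set $E\subset\HH$, define
\[
\alpha_{\infty,E}(p,r)=\inf_H\ \sup_{q\in B(p,r),\ 0<s\le r}\frac{|(E\sd H)\cap B(q,s)|}{r\,s^3},
\]
where $H$ runs over vertical half-spaces and $|\cdot|$ is Lebesgue measure. This is a form of $b\beta_{\partial E}$ that makes sense for rough sets. If $E$ has locally finite perimeter, with perimeter measure $|\partial E|$ and inner horizontal normal $\nu_E$, its \emph{excess} with respect to a unit vector $e\in\R^2$ is
\[
\Exc(E,e)=\frac12\int_\HH|\nu_E-e|^2\ud|\partial E|\le 2\Per(E).
\]
Here is our main result. The measure $r^{-1}\mathrm{d}p$ in it plays the part of surface measure at scale $r$.

\begin{thm}\label{thm:main}
There is a universal constant $C$ such that, for every $E\subset\HH$ of locally finite perimeter and every unit vector $e\in\R^2$,
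\begin{equation}\label{eq:main}
\int_0^\infty\int_\HH\alpha_{\infty,E}(p,r)^4\ud p\,\frac{\mathrm{d}r}{r^2}\le C\Exc(E,e).
\end{equation}
Moreover, for every measurable $E\subset \HH$ and every ball $B(p_0,R)$,
\begin{equation}\label{eq:main-local}
\int_0^R\int_{B(p_0,R)}\alpha_{\infty,E}(p,r)^4\ud p\,\frac{\mathrm{d}r}{r^2}\le C\Per(E;B(p_0,12R)).
\end{equation}
\end{thm}

For graphs this gives the following form of Theorem~\ref{thm:CLY}.

\begin{thm}\label{thm:graphs}
If $\Gamma\subset\HH$ is an $L$--intrinsic Lipschitz graph, $p_0\in\Gamma$ and $R>0$, then
\begin{equation}\label{eq:graphs}
\int_{\Gamma\cap B(p_0,R)}\int_0^R b\beta_\Gamma(p,r)^4\,\frac{\mathrm{d}r}{r}\ud\cH^3(p)\le C(L)R^3,
\end{equation}
with $C(L)\lesssim L^2$ for $L\le\frac12$. In particular, the same estimate holds for $\beta_{t,\Gamma}$ for all $1\le t\le\infty$. Conversely, for every $0<L\le\frac12$ there are a smooth $L$--intrinsic Lipschitz graph and a ball for which the left side is $\gtrsim L^2R^3$, even with $\beta_{1,\Gamma}$ in place of $b\beta_\Gamma$.
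\end{thm}

A closed set $S$ satisfies \emph{Condition B} with constant $\kappa$ up to scale $R$ if, for all $q\in S$ and $r\le R$, the ball $B(q,r)$ contains two balls of radius $\kappa r$ lying in different components of $\HH\setminus S$. Semmes surfaces are the Ahlfors regular sets with this property. Without assuming regularity, we obtain an analogue of the necessary condition in the traveling salesman theorem.

\begin{thm}\label{thm:condB}
There is a universal constant $C$ such that if $S\subset\HH$ satisfies Condition B with constant $\kappa$ up to scale $R$, then for every $p_0\in\HH$,
\[
\int_0^R\int_{B(p_0,R)}b\beta_S(p,r)^4\ud p\,\frac{\mathrm{d}r}{r^2}\lesssim_\kappa\cH^3(S\cap B(p_0,CR)).
\]
\end{thm}

The exponent $4$ cannot be lowered, by \cite{CLY2}. The bound \eqref{eq:main} resembles Bishop's estimate of the $\beta$--sum of an arc by its length minus its chord \cite{Bishop}. Unlike that estimate it is global in nature: the perimeter in \eqref{eq:main-local} cannot be replaced by the excess in the ball. Indeed, in the coordinates of Section~\ref{sec:prelim}, the set $\{(x+1)y>z\}$ has constant normal on $\{x>-1\}$ but is nowhere a vertical half-space. We have not tried to optimize the constants as $L\to1$ or $\kappa\to0$.

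The proof has three parts, and it does not use Theorem~\ref{thm:CLY}. First, an intrinsic Lipschitz function $u$ solves Burgers' equation $u_x+uu_z=g$ with bounded $g$ (see \cite{BCSC}). When $u$ is smooth and compactly supported, its vertical differences $D_hu$ satisfy
\[
\int_0^\infty\!\!\int_{\R^2}(D_hu)^4\,\frac{\mathrm{d}h}{h^3}=3\int_0^\infty\!\!\int_{\R^2}(D_hu)^2\,D_hg\,\frac{\mathrm{d}h}{h^2}.
\]
This is a higher-order relative of the K\'arm\'an--Howarth--Monin identities used by Goldman, Josien and Otto \cite{GJO}; see also \cite{GP}. By almost orthogonality, the right side is at most a constant times $\|g\|_2$ times the square root of the left side. This leads to \eqref{eq:main} for graphs.

Second, we treat almost minimizers of perimeter by a Lipschitz approximation modeled on Monti's \cite{Monti}. Third, we show that a set which maximizes a truncation of the left side of \eqref{eq:main}, minus a large multiple of the excess, is an almost minimizer. Reductions to quasiminimizers were used earlier by Young \cite{Young} and Naor and Young \cite{NY1}, and the penalization is in the spirit of the selection principle of \cite{CL}.

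Most of the argument works with $L_1$ averages. The passage to supremum norms is a telescoping argument of Sobolev type, as in \cite[Section 5]{Dor} and \cite[Section 6]{FO}. It reaches $t=\infty$ because the exponent $4$ exceeds the dimension $3$ of the surface.

\subsection{Outline of paper}
Section~\ref{sec:prelim} fixes notation and lists the standard facts that we need. In Section~\ref{sec:initial} we reduce the upper bounds in all three theorems to one estimate, Proposition~\ref{prop:main}. We prove that estimate for graphs in Section~\ref{sec:graphs}, for almost minimal sets in Section~\ref{sec:minimal}, and in general in Section~\ref{sec:proof}. Section~\ref{sec:sharp} contains the lower bound in Theorem~\ref{thm:graphs}.

\section{Preliminaries}\label{sec:prelim}

Implicit constants are universal unless we indicate otherwise.

\subsection{The Heisenberg group}
We take $\HH$ to be $\R^3$ with the product
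\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+yx').
\]
The map $(x,y,z)\mapsto(x,y,\frac{xy}2-z)$ converts these coordinates to the exponential coordinates of \cite{CLY3}. The Kor\'anyi metric is $d(p,q)=\|p^{-1}q\|$, where
\[
\|(x,y,z)\|^4=(x^2+y^2)^2+16\big(z-\tfrac{xy}2\big)^2 .
\]
Balls are open and connected, and $|B(p,r)|=cr^4$. The left-invariant horizontal fields are $X=\partial_x+y\partial_z$ and $Y=\partial_y$, and we write $pY^s=p\cdot(0,s,0)$. We freely use left translations, the dilations $(\lambda x,\lambda y,\lambda^2z)$, and the isometric automorphisms that rotate $(x,y)$.

Let $\pi(x,y,z)=(x,y)$ and $\Pi(x,y,z)=(x,z)$. Vertical planes and half-spaces are the $\pi$--preimages of lines and open half-planes. A vertical plane through the center of a ball bisects its volume. We have $\Pi(B(0,r))\subset[-r,r]\times[-r^2,r^2]$. Left translations act on the $(x,z)$--plane by area-preserving shears, which commute with the vertical differences
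\[
D_hf(x,z)=f(x,z+h)-f(x,z).
\]

\subsection{Sets of finite perimeter}
A set $E$ has locally finite perimeter if $D\one_E=(X\one_E,Y\one_E)$ is a Radon measure. We then write $D\one_E=\nu_E|\partial E|$ and $\Per(E;W)=|\partial E|(W)$. The excess is the total mass of
\[
\mu_{E,e}=\tfrac12|\nu_E-e|^2\,|\partial E|=|\partial E|-e\cdot D\one_E .
\]
We omit $e$ when $e=(0,1)$. If $E\sd F\Subset B$, then $D\one_E(B)=D\one_F(B)$, so
\begin{equation}\label{eq:null}
\mu_{E,e}(B)-\mu_{F,e}(B)=\Per(E;B)-\Per(F;B).
\end{equation}
Put $\theta_E(p,r)=r^{-4}\min\{|E\cap B(p,r)|,|B(p,r)\setminus E|\}$. The following facts are standard. See \cite{GN} for (F1) and (F2), \cite{FSSC1} for (F3) and (F4), and \cite{FS} for (F5).

\begin{itemize}
\item[(F1)] A sequence of sets with locally bounded perimeters has a subsequence converging in $L^1_{\mathrm{loc}}$. On open sets, the perimeter, and hence also $\mu_{E,e}$, is lower semicontinuous under this convergence.
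\item[(F2)] $\theta_E(p,r)^{3/4}\lesssim r^{-3}\Per(E;B(p,2r))$.
\item[(F3)] The measure $|\partial E|$ is comparable to the restriction of $\cH^3$ to the reduced boundary $\partial^*E$. The blow-ups of $E$ at $p\in\partial^*E$ converge in $L^1_{\mathrm{loc}}$ to the vertical half-space through $0$ with inner normal $\nu_E(p)$.
\item[(F4)] If $\mu_E=0$, then $E=\{y>c\}$ up to a null set, for some $c\in[-\infty,\infty]$.
\item[(F5)] If $U,W$ are open and $\cH^3(W\cap\partial U)<\infty$, then $U$ has finite perimeter in $W$.
\item[(F6)] If $E$ and $F$ have finite perimeter in $B(p,2r)$, there is a ball $B'=B(p,\rho)$ with $r<\rho<2r$ such that $|\partial E|(\partial B')=0$ and the set $E'=(F\cap B')\cup(E\setminus B')$ satisfies
\[
|\partial E'|(\partial B')\le r^{-1}|(E\sd F)\cap B(p,2r)|.
\]
\end{itemize}
For (F6), interpolate between $\one_F$ and $\one_E$ with Lipschitz functions of $d(p,\cdot)$, at a radius where the derivative of $\rho\mapsto|(E\sd F)\cap B(p,\rho)|$ is at most its average.

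\subsection{Intrinsic Lipschitz graphs and Burgers' equation}
For $0<L<1$, an \emph{$L$--intrinsic Lipschitz graph} is a set $\Gamma=\{y=u(x,z)\}$, with $u\colon\R^2\to\R$, on which the coordinate $y$ is $L$--Lipschitz for $d$. We put $\Gamma^\pm=\{\pm(y-u)>0\}$.

If $\Phi\colon\HH\to\R$ is $L$--Lipschitz, then $y-\Phi$ increases at rate at least $1-L$ along the lines $s\mapsto pY^s$. Hence $\{y=\Phi\}$ is an $L$--intrinsic Lipschitz graph, and $\Gamma^+=\{y>\Phi\}$. By McShane's theorem, every nonempty set on which $y$ is $L$--Lipschitz lies in such a graph (compare \cite[Theorem 27]{NY1}). In particular, every $L$--intrinsic Lipschitz graph has this form.

It follows that $u$ is continuous, that
\begin{equation}\label{eq:holder}
|D_hu|\lesssim_L|h|^{1/2},\qquad\text{and}\qquad |u(x,z)|\lesssim_L|x|+|z|^{1/2}\ \text{ if }0\in\Gamma.
\end{equation}
Also, $\Gamma$ satisfies Condition B at all scales with $\kappa=(1-L)/4$, using the balls centered at $qY^{\pm r/2}$. We identify $\Gamma$ with $\R^2$ through $\Pi$ and let $\sigma$ be Lebesgue measure carried to $\Gamma$. It is Ahlfors $3$--regular and comparable to $\cH^3|_\Gamma$, with constants depending on $L$ \cite{FS}.

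By Fubini's theorem $Y\one_{\Gamma^+}=\sigma$. The function $y-\Phi$ is nondecreasing along the flow of $aX+Y$ whenever $L\sqrt{1+a^2}\le1$. Therefore
\begin{equation}\label{eq:g}
D\one_{\Gamma^+}=(-g,1)\,\sigma,\qquad |g|\le\frac{L}{\sqrt{1-L^2}},\qquad\mu_{\Gamma^+}(\HH)\le\frac12\int g^2 ,
\end{equation}
for a function $g$ on $\R^2$, the \emph{intrinsic gradient}. Test the first component against $\psi(x,z)y^{k-1}$, cut off for large $|y|$. This gives, in the sense of distributions,
\begin{equation}\label{eq:burgers}
\partial_xu^k+\tfrac{k}{k+1}\partial_zu^{k+1}=ku^{k-1}g\qquad(k=1,2,\dots).
\end{equation}

\begin{lemma}\label{lem:truncate}
Let $\Gamma$ be an $L$--intrinsic Lipschitz graph, $p\in\Gamma$ and $R>0$. There is an $L$--intrinsic Lipschitz graph $\tilde\Gamma$ with $\tilde\Gamma^\pm\cap B(p,R)=\Gamma^\pm\cap B(p,R)$ whose intrinsic gradient satisfies $\int\tilde g^2\lesssim\frac{L^2}{1-L^2}R^3$.
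\end{lemma}
\begin{proof}
Assume $p=0$, so that $\Phi(0)=0$. Replace $\Phi$ by $\max\{-\Lambda,\min\{\Phi,\Lambda\}\}$, where $\Lambda(q)=L(2R-\|q\|)_+$. The new function is $L$--Lipschitz, equals $\Phi$ on $B(0,R)$, and vanishes outside $B(0,2R)$. Now use \eqref{eq:g}.
\end{proof}

\section{Initial reductions}\label{sec:initial}

For measurable $E\subset\HH$ and $A\subset\HH\times(0,\infty)$, define
\[
\alpha_E(p,r)=\min_H\frac{|(E\sd H)\cap B(p,r)|}{|B(p,r)|},\qquad
J(E;A)=\int_A\alpha_E(p,r)^4\ud p\,\frac{\mathrm{d}r}{r^2},
\]
where $H$ runs over vertical half-spaces. We write $J(E)$ when $A=\HH\times(0,\infty)$. Note that $\alpha_E\le1$, and that $\alpha_E(p,r)\le(s/r)^4\alpha_E(q,s)$ if $B(p,r)\subset B(q,s)$. All of our upper bounds come from the following statement.

\begin{prop}\label{prop:main}
If $E\subset \HH$ has locally finite perimeter, then $J(E)\lesssim\mu_E(\HH)$.
\end{prop}

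We first compare $\alpha_{\infty,E}$ with $\alpha_E$.

\begin{lemma}\label{lem:sup}
For every measurable $E$, the left side of \eqref{eq:main} is $\lesssim J(E)$.
\end{lemma}
\begin{proof}
We claim that for vertical half-spaces $H,H'$ and $s\le r$,
\begin{equation}\label{eq:halfspaces}
s^{-3}|(H\setminus H')\cap B(q,s)|\lesssim r^{-3}|(H\setminus H')\cap B(q,2r)|.
\end{equation}
The set $W=\pi(H\setminus H')$ is an intersection of two half-planes, so there is a unit vector $v$ with $W+\lambda v\subset W$ for all $\lambda\ge0$. Let $\Delta_s$ be the disc of radius $s$ about $\pi(q)$. The sets $(W\cap\Delta_s)+2jsv$, for integers $0\le j\le r/(4s)$, are disjoint subsets of $W\cap\Delta_{3r/2}$. Hence $|W\cap\Delta_s|\le\frac{4s}r|W\cap\Delta_{3r/2}|$. The fibers of $\pi$ have length at most $s^2$ in $B(q,s)$, and those over $\Delta_{3r/2}$ have length $\gtrsim r^2$ in $B(q,2r)$. This proves \eqref{eq:halfspaces}.

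Fix $(p,r)$ and $q\in B(p,r)$, and let $r_k=2^{-k}r$. Let $H_0$ realize $a_0=\alpha_E(p,3r)$, and for $k\ge1$ let $H_k$ realize $a_k=\alpha_E(q,2r_k)$. Suppose $r_{n+1}<s\le r_n$. The set $E\sd H_0$ is covered by $E\sd H_n$ and the sets $H_k\sd H_{k-1}$, $1\le k\le n$. Applying \eqref{eq:halfspaces} at radius $r_k$ to each of the latter gives
\[
s^{-3}|(E\sd H_0)\cap B(q,s)|\lesssim\sum_{k\ge0}r_ka_k .
\]
We have $a_k\lesssim\alpha_E(q',4r_k)$ for all $q'$ in a ball of radius $r_k$ contained in $B(p,2r)$. Hence
\[
\alpha_{\infty,E}(p,r)\lesssim\sum_{k\ge0}\Big(r^{-4}\int_{B(p,2r)}\alpha_E(q',4r_k)^4\ud q'\Big)^{1/4}.
\]
By Fubini's theorem and a change of variables, the $k$th term has norm $\approx2^{-k/4}J(E)^{1/4}$ in $L_4(\mathrm{d}p\,\mathrm{d}r/r^2)$. Minkowski's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a rotation, \eqref{eq:main} follows from Proposition~\ref{prop:main} and Lemma~\ref{lem:sup}.

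For \eqref{eq:main-local}, write $B_s=B(p_0,s)$ and assume $\Per(E;B_{12R})<\infty$. Passing to the complement if necessary, we may assume that $E$ fills at most half of $B_{6R}$. Then (F2) gives $|E\cap B_{6R}|\lesssim R\Per(E;B_{12R})$. By (F6), there is $\rho\in(3R,6R)$ with $\Per(E\cap B_\rho)\lesssim\Per(E;B_{12R})$. The left side of \eqref{eq:main-local} depends only on $E\cap B_{3R}$, so we can apply \eqref{eq:main} to $E\cap B_\rho$.
\end{proof}

\begin{lemma}\label{lem:bbeta}
There is a universal constant $K_0$ with the following property. Let $S$ satisfy Condition B with constant $\kappa$ up to scale $r$, and let $U_1,U_2,\dots$ be the components of $\HH\setminus S$. Then for every $p\in\HH$,
\[
b\beta_S(p,r)\lesssim_\kappa\sup_i\alpha_{\infty,U_i}(p,K_0r).
\]
\end{lemma}
\begin{proof}
Choose $K_0\ge2$ so that every vertical half-space meeting $B(p,2r)$ fills at least $\frac25$ of $B(p,K_0r)$. We may assume that $S$ meets $B(p,r)$, since otherwise $b\beta_S(p,r)=0$. Let $a$ be any number larger than the supremum. As $b\beta_S\le4$, we may assume that $a$ is small in terms of $\kappa$.

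Choose half-spaces $H_i$ with $|(U_i\sd H_i)\cap B(q,\rho)|\le aK_0r\rho^3$ for all $q\in B(p,K_0r)$ and $\rho\le K_0r$. For a suitable $s\approx_\kappa ar$, with $s\le r$, the set $U_i\sd H_i$ fills less than half of any ball of radius $s$ or $\kappa s$ centered in $B(p,2r)$. If $H_i$ meets $B(p,2r)$, then $U_i$ fills more than a third of $B(p,K_0r)$. So this happens for at most two indices $i$.

Let $q\in S\cap B(p,r)$. Then $B(q,s)$ contains balls of radius $\kappa s$ in two different components $U_i$, $U_j$. These balls meet $H_i$ and $H_j$ respectively, so the pair $\{i,j\}$ does not depend on $q$; say it is $\{1,2\}$. The ball in $U_1$ meets $H_1$, and the ball in $U_2$ meets the complement of $H_1$. Hence $d(q,\partial H_1)\le s$.

Conversely, if $q\in\partial H_1\cap B(p,r)$, then $H_1$ fills exactly half of $B(q,s)$. So this ball meets both $U_1$ and its complement, and $d(q,S)\le s$. Thus $b\beta_S(p,r)\le2s/r$.
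\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:condB}]
Let $W=B(p_0,12K_0R)$ and assume $\cH^3(S\cap W)<\infty$. By (F5), each $U_i$ has finite perimeter in $W$. By (F3), $U_i$ has density $\frac12$ at the points of $\partial^*U_i\subset S$, so no point belongs to three of these reduced boundaries. Hence $\sum_i\Per(U_i;W)\lesssim\cH^3(S\cap W)$. Now bound the fourth power of the supremum in Lemma~\ref{lem:bbeta} by the sum of the fourth powers, and apply \eqref{eq:main-local} to each $U_i$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:graphs}]
The left side depends only on $\Gamma\cap B(p_0,3R)$. By Lemma~\ref{lem:truncate} and \eqref{eq:g}, we may therefore assume $\mu_{\Gamma^+}(\HH)\lesssim\frac{L^2}{1-L^2}R^3$. If $d(p,q)<r$, then $b\beta_\Gamma(p,r)\le2\,b\beta_\Gamma(q,2r)$. Average over $q$, and use Ahlfors regularity and Lemma~\ref{lem:bbeta}, noting that $\alpha_{\infty,\Gamma^-}=\alpha_{\infty,\Gamma^+}$. This gives
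\[
\int_\Gamma b\beta_\Gamma(p,r)^4\ud\cH^3(p)\lesssim_L\frac1r\int_\HH\alpha_{\infty,\Gamma^+}(q,2K_0r)^4\ud q ,
\]
with a constant that is uniform for $L\le\frac12$. Integrate against $\mathrm{d}r/r$ and apply \eqref{eq:main}.
\end{proof}

\section{Graphs with finite energy}\label{sec:graphs}

In this section $\Gamma=\{y=u(x,z)\}$ is a $\frac12$--intrinsic Lipschitz graph with intrinsic gradient $g\in L_2(\R^2)$. Norms are taken on $\R^2$.

\begin{prop}\label{prop:graph}
$J(\Gamma^+)\lesssim\int g^2$.
\end{prop}

Since $u$ need not decay, we will have to localize the identity from the introduction. The next lemma controls the resulting errors.

\begin{lemma}\label{lem:bmo}
Let $a>0$ and $\int g^2\le a^3$. Then $\|u(x,\cdot)\|_{\mathrm{BMO}(\R)}\lesssim a$ for every $x$.
\end{lemma}
\begin{proof}
Fix $x$ and an interval $I$. After a left translation, $x=0$, $I=[-\ell,\ell]$, and $0$ is a median of $u(0,\cdot)$ on $I$. For $\lambda>0$ let
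\[
I_-=\{z\in I:u(0,z)\le0\},\qquad I_+=\{z\in I:u(0,z)>3\lambda\},
\]
so that $|I_+|\le|I_-|$. Consider the $X$--segments $t\mapsto(t,y,z+ty)$, $|t|\le3\ell/\lambda$, in two families. The first has $(y,z)\in(0,\lambda)\times I_-$, and these segments lie in $\Gamma^+$ at $t=0$. The second has $(y,z)\in(2\lambda,3\lambda)\times I_+$, and these lie in $\Gamma^-$ at $t=0$.

Take one segment from each family, with parameters $y_1<y_2$. Their $\Pi$--projections cross at a time $|t|\le2\ell/\lambda$. At the crossing point $u>y_1$ or $u<y_2$, so one of the two segments meets both of the open sets $\Gamma^\pm$. Consequently, in one of the two families, every segment meets both $\Gamma^+$ and $\Gamma^-$.

The map $(t,y,z)\mapsto(t,y,z+ty)$ preserves volume and carries $\partial_t$ to $X$. All the segments project into $P=[-3\ell/\lambda,3\ell/\lambda]\times[-10\ell,10\ell]$. Integrating the variation of $\one_{\Gamma^+}$ over the family, we get
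\[
\lambda|I_+|\le|X\one_{\Gamma^+}|(\Pi^{-1}P)=\int_P|g|\lesssim a^{3/2}\ell\lambda^{-1/2}.
\]
The set where $u<-3\lambda$ is handled in the same way. So $|\{z\in I:|u(0,z)|>3\lambda\}|\lesssim\ell\min\{1,(a/\lambda)^{3/2}\}$, and integration in $\lambda$ gives $\int_I|u(0,z)|\ud z\lesssim a\ell$.
\end{proof}

\begin{lemma}\label{lem:vertical}
$\displaystyle\int_0^\infty\|D_hu\|_4^4\,\frac{\mathrm{d}h}{h^3}\lesssim\int g^2$.
\end{lemma}
\begin{proof}
Assume $0\in\Gamma$, let $a>0$ satisfy $\int g^2\le a^3$, and write $w=w_h=D_hu$.

\emph{Step 1: the identity.} Let $u_i=u(x,z_i)$ and $g_i=g(x,z_i)$ for $i=1,2$. By \eqref{eq:burgers}, $x\mapsto\int u^k\psi(z)\ud z$ is locally Lipschitz for each test function $\psi$. So we can test against products $\psi_0(x)\psi_1(z_1)\psi_2(z_2)$ and use the Leibniz rule in $x$. For $j,k\ge0$ this gives
\[
\partial_x(u_1^ju_2^k)+\tfrac j{j+1}\partial_{z_1}(u_1^{j+1}u_2^k)+\tfrac k{k+1}\partial_{z_2}(u_1^ju_2^{k+1})=ju_1^{j-1}u_2^kg_1+ku_1^ju_2^{k-1}g_2 .
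\]
Sum over the monomials of $w^3=(u_2-u_1)^3$. Discarding flux terms that do not depend on the variable of differentiation, we find
\[
\partial_xw^3+\partial_{z_1}\big(u_1w^3+\tfrac14w^4\big)+\partial_{z_2}\big(u_2w^3-\tfrac14w^4\big)=3w^2(g_2-g_1).
\]
In the variables $z=z_1$ and $h=z_2-z_1$, this is the distributional identity
\begin{equation}\label{eq:khm}
\partial_xw^3+\partial_z\big(uw^3+\tfrac14w^4\big)+\tfrac12\partial_hw^4=3w^2D_hg .
\end{equation}

\emph{Step 2: the weights.} Fix $0<\epsilon<\ell$. By Peano's theorem and \eqref{eq:holder}, there is a $C^1$ function $\gamma\colon\R\to\R$ of polynomial growth with
\[
\gamma(0)=0,\qquad\gamma'(x)=\frac1{2\ell}\int_{\gamma(x)-\ell}^{\gamma(x)+\ell}u(x,z)\ud z .
\]
Let $\eta(x,z)=\exp\big(-(a|x|+|z-\gamma(x)|)/\ell\big)\le 1$. For $|h|\le\ell$ we have $\eta(x,z+h)\approx\eta(x,z)$ and $|D_h\eta^2|\lesssim\eta^2|h|/\ell$. By Lemma~\ref{lem:bmo} and the John--Nirenberg inequality on each line $\{x\}\times\R$,
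\begin{equation}\label{eq:eta}
a\|\eta\|_4+\|\eta\,(u-\gamma')\|_4\lesssim a^{3/4}\ell^{1/2}.
\end{equation}
For $0<h\le\ell$ put
\[
b(h)=h^{-1/2}\|\eta w_h\|_4,\qquad\phi(h)=\max\{h,\epsilon\}^{-2}-\ell^{-2},\qquad m(h)=h^2\phi(h)\in[0,1].
\]
By \eqref{eq:holder}, $b$ is bounded. Define
\[
V_\epsilon=\int_\epsilon^\ell b^4\,\frac{\mathrm{d}h}h,\qquad W_\epsilon=\int_0^\ell mb^4\,\frac{\mathrm{d}h}h,\qquad\tau_\epsilon=\int_0^\epsilon\Big(\frac h\epsilon\Big)^2b^4\,\frac{\mathrm{d}h}h .
\]
These are finite, and $W_\epsilon\le V_\epsilon+\tau_\epsilon$.

We test \eqref{eq:khm} against $\eta^4\phi(h)$ on $\{0<h<\ell\}$. There are no boundary terms, since $\eta$ decays exponentially, $\phi(\ell)=0$, and the continuous function $w$ vanishes at $h=0$. The result is $V_\epsilon=3I_1+I_2$, where
\[
I_1=\int_0^\ell\phi\int\eta^4w^2D_hg\ud x\ud z\ud h,\qquad
I_2=\int_0^\ell\phi\int w^3\big(\partial_x+(u+\tfrac w4)\partial_z\big)\eta^4\ud x\ud z\ud h .
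\]

\emph{Step 3: the error term.} We have
\[
\big|\big(\partial_x+(u+\tfrac w4)\partial_z\big)\eta^4\big|\le4\ell^{-1}\eta^4\big(a+|u+\tfrac w4-\gamma'|\big),
\]
and $u+\frac w4$ is a convex combination of $u(x,z)$ and $u(x,z+h)$. By \eqref{eq:eta} and two applications of H\"older's inequality,
\[
|I_2|\lesssim a^{3/4}\int_0^\ell m\,b^3\Big(\frac h\ell\Big)^{1/2}\frac{\mathrm{d}h}h\lesssim a^{3/4}W_\epsilon^{3/4}.
\]

\emph{Step 4: the main term.} Let $f_h=\eta^2w_h$. Then $\|f_h\|_4\le h^{1/2}b(h)$, and
\[
I_1=\langle g,\mathcal T\rangle,\qquad\mathcal T=\int_0^\ell\phi(h)\,D_{-h}(f_h^2)\ud h .
\]
Let $0<k\le h\le\ell$. Since $D_kw_h=D_hw_k$, the properties of $\eta$ give
\[
\|D_kf_h\|_4\lesssim k^{1/2}b(k)+\frac k\ell h^{1/2}b(h)\le k^{1/2}\big(b(k)+b(h)\big).
\]
Moving the shorter difference onto the other factor, we obtain
\begin{align*}
\big|\langle D_{-h}(f_h^2),D_{-k}(f_k^2)\rangle\big|&=\big|\langle D_{-h}D_k(f_h^2),f_k^2\rangle\big|\\
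&\le4\|f_h\|_4\|D_kf_h\|_4\|f_k\|_4^2\lesssim h^{1/2}k^{3/2}\big(b(h)^4+b(k)^4\big).
\end{align*}
Therefore
\[
\|\mathcal T\|_2^2\lesssim\iint_{0<k<h<\ell}m(h)m(k)\Big(\frac kh\Big)^{1/2}\big(b(h)^4+b(k)^4\big)\frac{\mathrm{d}k}k\frac{\mathrm{d}h}h\lesssim W_\epsilon ,
\]
and $|I_1|\lesssim a^{3/2}W_\epsilon^{1/2}$.

\emph{Step 5: conclusion.} By Young's inequality, $V_\epsilon\le\frac12W_\epsilon+Ca^3$, so $V_\epsilon\le\tau_\epsilon+2Ca^3$. Since $b$ is bounded, $\tau_\epsilon$ is bounded independently of $\epsilon$, and thus $\int_0^\ell b^4\ud h/h<\infty$. This in turn forces $\tau_\epsilon\to0$ as $\epsilon\to0$. Hence
\[
\int_0^\ell\|\eta w_h\|_4^4\,\frac{\mathrm{d}h}{h^3}\le2Ca^3 .
\]
Finally, $|\gamma'|\lesssim|x|+|\gamma|^{1/2}+\ell^{1/2}$, so for fixed $x$ we have $\gamma(x)=O(\ell^{1/2})$ as $\ell\to\infty$. Thus $\eta\to1$ pointwise, and Fatou's lemma completes the proof.
\end{proof}

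\begin{proof}[Proof of Proposition~\ref{prop:graph}]
For $r\in2^\Z$ let $\mathcal N_r$ be a maximal $\frac r3$--separated subset of $\Gamma$. If $\frac r6<s\le\frac r3$ and $\alpha_{\Gamma^+}(q,s)>0$, then $B(q,s)$ meets $\Gamma$, so it lies in $B(p,r)$ for some $p\in\mathcal N_r$. Hence
\begin{equation}\label{eq:discrete}
J(\Gamma^+)\lesssim\sum_{r\in2^\Z}\sum_{p\in\mathcal N_r}\alpha_{\Gamma^+}(p,r)^4r^3 .
\end{equation}

To estimate one term, normalize $p=0$ and $r=1$, so that $|u|\lesssim1$ on $P=[-1,1]^2$. Fix a smooth probability density $\omega$ supported in $(-1,1)$, and put
\[
\bar u(x)=\int u(x,z)\omega(z)\ud z,\qquad v=\int_P|u-\bar u|,\qquad\Psi(x)=\int_0^x\!\!\int g(x',z)\omega(z)\ud z\ud x' .
\]
By \eqref{eq:burgers}, $\bar u'-\Psi'=\frac12\int(u^2-\bar u^2)\omega'\ud z$, which has norm $\lesssim v$ in $L_1(-1,1)$. With $l$ running over affine functions of $x$, it follows that
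\[
\alpha_{\Gamma^+}(0,1)\lesssim\inf_l\int_P|u-l|\lesssim v+\inf_l\|\Psi-l\|_{L_1(-1,1)} .
\]
By duality, the last infimum equals $\int_{-1}^1\Psi\xi$ for some $|\xi|\le1$ orthogonal to $1$ and $x$. The function $\Xi(x)=\int_x^1\xi$ vanishes at $\pm1$ and has mean zero on $[-1,1]$; extend it by zero. Then $\int\Psi\xi=\langle g,\psi\rangle$, where $\psi=\Xi(x)\omega(z)$.

Undoing the normalization, we have shown that
\[
\alpha_{\Gamma^+}(p,r)\lesssim v_{p,r}+r^{-3}|\langle g,\psi_{p,r}\rangle|,\qquad
v_{p,r}^4\lesssim r^{-9}\int_0^{2r^2}\!\!\int_{\Gamma\cap B(p,Cr)}(D_hu)^4\ud\sigma\ud h .
\]
Here $\psi_{p,r}$, as a function on $\Gamma$, is supported in $B(p,Cr)$, is bounded by $C$, is $C/r$--Lipschitz for $d$, and has $\sigma$--mean zero. By bounded overlap and Lemma~\ref{lem:vertical},
\[
\sum_{r,p}v_{p,r}^4r^3\lesssim\sum_rr^{-6}\int_0^{2r^2}\|D_hu\|_4^4\ud h\lesssim\int g^2 .
\]

For $s\le r$ we have $|\langle\psi_{p,r},\psi_{q,s}\rangle|\lesssim s^4/r$, and this inner product vanishes unless $d(p,q)\lesssim r$. By Ahlfors regularity, $\sum_{s}\sum_{q\in\mathcal N_s}|\langle\psi_{p,r},\psi_{q,s}\rangle|\lesssim r^3$, where $s$ runs over all of $2^\Z$. So $\|\sum c_{p,r}\psi_{p,r}\|_2^2\lesssim\sum c_{p,r}^2r^3$ for all finite sums, and by duality
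\[
\sum_{r,p}\big(r^{-3}\langle g,\psi_{p,r}\rangle\big)^2r^3\lesssim\int g^2 .
\]
Since $|g|\le1$, the quantities in parentheses are bounded, so the same estimate holds with fourth powers. Together with \eqref{eq:discrete}, this proves the proposition.
\end{proof}

For a ball $B=B(p,r)$, let $T(B)=B(p,2r)\times(0,r]$. Then $J(E;T(B))$ depends only on $E\cap B(p,3r)$. Proposition~\ref{prop:graph} and Lemma~\ref{lem:truncate} show that
\begin{equation}\label{eq:graph-local}
J(\Gamma^+;T(B(p,r)))\lesssim r^3
\end{equation}
for every ball and every $\frac12$--intrinsic Lipschitz graph $\Gamma$, whether or not $g\in L_2$.

\section{Almost minimal sets}\label{sec:minimal}

We begin by recording how $J$ changes when a set is modified inside some balls.

\begin{lemma}\label{lem:compare}
Let $B_i=B(q_i,r_i)$ be countably many balls, and suppose that $(E\sd F)\cap B(p,r)\subset\bigcup_iB_i$ for all $(p,r)\in A$. Then
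\[
J(E;A)\le J(F;A)+\sum_iJ(E;A\cap T(B_i))+C\sum_ir_i^3 .
\]
\end{lemma}
\begin{proof}
Let $(p,r)\in A\setminus\bigcup_iT(B_i)$. If $B_i$ meets $B(p,r)$, then $r_i<r$ and $d(p,q_i)<2r$. Since $\alpha_E,\alpha_F\le1$, we get
\[
\alpha_E(p,r)^4\le\alpha_F(p,r)^4+4\sum_i\Big(\frac{r_i}r\Big)^4\one_{\{r>r_i,\ d(p,q_i)<2r\}} .
\]
The integral of the $i$th term against $\mathrm{d}p\,\mathrm{d}r/r^2$ is a constant times $r_i^4\int_{r_i}^\infty r^{-2}\ud r=r_i^3$.
\end{proof}

\begin{defn}
Let $\delta>0$ and $0<R\le\infty$. A set $E$ of locally finite perimeter is \emph{$\delta$--minimal up to scale $R$} if
\[
\Per(E;B)\le\Per(F;B)+\delta r^3
\]
whenever $B$ is a ball of radius $r\le R$ and $E\sd F\Subset B$.
\end{defn}

Let $E$ be such a set and let $2r\le R$. Compare $E$ with the set $E'$ of (F6), taking $F$ to be $\emptyset$, $\HH$, or a vertical half-space $H$ with inner normal $e$. Using \eqref{eq:null} in the last case, we get
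\begin{align}
\Per(E;B(p,r))&\lesssim(\theta_E(p,2r)+\delta)\,r^3,\label{eq:cacc0}\\
\mu_{E,e}(B(p,r))&\lesssim r^{-1}|(E\sd H)\cap B(p,2r)|+\delta r^3.\label{eq:cacc}
\end{align}

\begin{lemma}\label{lem:density}
There is $c_0>0$ with the following property. If $E$ is $c_0$--minimal up to scale $R$, then after a change on a null set, $E$ is open and $\partial E$ is the support of $|\partial E|$. For $p\in\partial E$ and $r\le R$,
\[
\theta_E(p,r)\ge c_0\qquad\text{and}\qquad\Per(E;B(p,r))\approx r^3 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:cacc0} and (F2), $\theta_E(p,r/4)\le C(\theta_E(p,r)+c_0)^{4/3}$ for $r\le R$. Choose $c_0<\frac12|B(0,1)|$ with $C(2c_0)^{4/3}\le c_0$. If $\theta_E(p,r)\le c_0$, then $\theta_E(p,4^{-k}r)\le c_0$ for all $k$, and by (F3) this is impossible for $p\in\partial^*E$. By continuity, $\theta_E(p,r)\ge c_0$ on the support $S$ of $|\partial E|$.

The perimeter bounds now follow from (F2) and \eqref{eq:cacc0}. The Lebesgue density theorem gives $|S|=0$. The function $\one_E$ is almost everywhere constant on each component of $\HH\setminus S$, and we replace $E$ by the union of the components on which it equals $1$.
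\end{proof}

We always use this representative. By \eqref{eq:cacc0} and (F1), a sequence of sets $E_k$ that are $c_0$--minimal up to scale $R$ has a subsequence converging to some $E_\infty$. If $p_k\in\partial E_k$ and $p_k\to p$, then
\begin{equation}\label{eq:limit}
\theta_{E_\infty}(p,r)\ge c_0\qquad\text{for all }r\le R .
\end{equation}

\begin{lemma}\label{lem:height}
There is $K\ge1$ with the following property. Suppose that $E$ is $c_0$--minimal up to scale $Kr$, that $p\in\partial E$, and that $\mu_E(B(p,Kr))\le K^{-1}r^3$. Let $q\in B(p,r)$. If $y(q)-y(p)>\frac r{100}$, then $q\in E$. If $y(q)-y(p)<-\frac r{100}$, then $q\notin\overline E$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $(E_k,q_k)$ with $p=0$, $r=1$ and $K=k$. Pass to a subsequence with $E_k\to E_\infty$ and $q_k\to q$, so that $|y(q)|\ge\frac1{100}$. By (F1), $\mu_{E_\infty}=0$. By (F4) and \eqref{eq:limit} at the origin, $E_\infty=\{y>0\}$.

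By \eqref{eq:limit} again, $\partial E_k$ misses $B(q,\frac1{200})$ for large $k$. So this ball lies either in $E_k$ or outside $\overline{E_k}$. Since $E_k\to\{y>0\}$, the first alternative holds if $y(q)>0$ and the second if $y(q)<0$. This is a contradiction.
\end{proof}

The next approximation follows the scheme of \cite{Monti}. We need to cover the whole of $E\sd\Gamma^+$, and to allow $R=\infty$, in which case $B(0,R)$ means $\HH$.

\begin{prop}\label{prop:approx}
There are $N\ge1$ and $\epsilon_1>0$ with the following property. Let $0<R\le\infty$, let $E$ be $c_0$--minimal up to scale $NR$, and suppose that $\partial E$ meets $B(0,R/2)$. Suppose that $\mathcal E=\mu_E(B(0,NR))$ is finite and at most $\epsilon_1R^3$. Then there are a $\frac12$--intrinsic Lipschitz graph $\Gamma$ and balls $B_i$ of radii $r_i$ such that
\[
(E\sd\Gamma^+)\cap B(0,R)\subset\bigcup_iB_i,\qquad\sum_ir_i^3\lesssim\mathcal E .
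\]
If $R=\infty$, then in addition the intrinsic gradient of $\Gamma$ satisfies $\int g^2\lesssim\mathcal E$.
\end{prop}
\begin{proof}
Let $N=60K$, and let $G$ be the closed set of points $p\in\partial E$ with $\|p\|\le3R$ such that
\[
\mu_E(B(p,s))\le K^{-4}s^3\qquad\text{for all }0<s\le12KR .
\]
Lemma~\ref{lem:height} applies at every $p\in G$ with every $r\le12R$. By the $5r$--covering lemma and the upper perimeter bound in Lemma~\ref{lem:density},
\begin{equation}\label{eq:bad}
\Per(E;B(0,3R)\setminus G)\lesssim\mathcal E .
\end{equation}
By the lower perimeter bound, $G$ meets $B(0,R)$ if $\epsilon_1$ is small. For distinct $p,p'\in G$, Lemma~\ref{lem:height} with $r=2d(p,p')$ gives $|y(p)-y(p')|\le\frac1{50}d(p,p')$. So $G$ lies in a graph $\Gamma=\{y=\Phi\}$, where $\Phi$ is $\frac1{50}$--Lipschitz.

Let $Z$ be the set of points of $B(0,R)$ that lie in $E\sd\Gamma^+$ or in $\Gamma\setminus G$. It is disjoint from $G$. For $q\in Z$, put $d_q=d(q,G)\in(0,2R)$ and choose $p\in G$ with $d(q,p)=d_q$. We apply Lemma~\ref{lem:height} at $p$ with $r=2d_q$. If $y(q)-y(p)>d_q/50$, then $q\in E\cap\Gamma^+$. If $y(q)-y(p)<-d_q/50$, then $q\in\Gamma^-\setminus E$. Both contradict $q\in Z$, so $|y(q)-y(p)|\le d_q/50$.

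The same lemma now shows that $qY^{d_q/10}\in E$ and $qY^{-d_q/10}\notin E$. So $\partial E$ passes within $d_q/10$ of $q$, and
\begin{equation}\label{eq:whitney}
\Per(E;B(q,d_q))\gtrsim d_q^3,\qquad B(q,d_q)\subset B(0,3R)\setminus G .
\end{equation}
By \eqref{eq:bad}, the radii $d_q$ are bounded. Choose a disjoint subfamily of the balls $B(q,d_q)$ whose fivefold enlargements $B_i$ cover $Z$. Then \eqref{eq:bad} and \eqref{eq:whitney} give $\sum r_i^3\lesssim\mathcal E$.

Now let $R=\infty$. The $B_i$ cover $\Gamma\setminus G$, so $\int_{\Gamma\setminus G}g^2\ud\sigma\lesssim\sum r_i^3\lesssim\mathcal E$. On $G$, both $\sigma$ and $|\partial E|$ are comparable to $\cH^3$. Almost every $p\in G$ lies in $\partial^*E\cap\partial^*\Gamma^+$ and satisfies $\Per(E;B(p,r)\setminus G)=o(r^3)$ as $r\to0$. At such a point, \eqref{eq:whitney} shows that $(E\sd\Gamma^+)\cap B(p,r)$ lies within distance $o(r)$ of $\Gamma$, so it has volume $o(r^4)$. Thus $E$ and $\Gamma^+$ have the same blow-up at $p$, and
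\[
\nu_E(p)=\nu_{\Gamma^+}(p)=\frac{(-g,1)}{\sqrt{1+g^2}} .
\]
Hence $|g|\lesssim|\nu_E-(0,1)|$ almost everywhere on $G$, and $\int_Gg^2\ud\sigma\lesssim\mathcal E$.
\end{proof}

\begin{prop}\label{prop:carleson}
There is a universal $\delta\in(0,c_0]$ such that if $E$ is $\delta$--minimal up to scale $R$, then $J(E;T(B))\lesssim r^3$ for every ball $B$ of radius $r\le2R$.
\end{prop}
\begin{proof}
Since $\alpha_E\le1$, a covering argument reduces us to $r\le R$, and by scaling to $r=R=1$. We fix $\delta$ at the end of the proof; the implicit constants below do not depend on it.

Let $J_k(E;A)=J(E;A\cap\{r\ge1/k\})$. Let $M_k<\infty$ be the supremum of $J_k(E;T(B(0,1)))$ over all $E$ that are $\delta$--minimal up to scale $1$. For each such $E$, translation and scaling give
\begin{equation}\label{eq:Mk}
J_k(E;T(B(q,s)))\le M_ks^3\qquad\text{for all }q\in\HH,\ s\le1 .
\end{equation}
We must show that the nondecreasing sequence $M_k$ is bounded. Suppose it is not. Choose $E_k$ with $J_k(E_k;T(B(0,1)))\ge M_k/2$, and pass to a subsequence with $E_k\to E_\infty$. Then $\Per(E_\infty;B(0,4))\lesssim1$. Let
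\[
S=\{p:\|p\|\le3\text{ and }\theta_{E_\infty}(p,r)\ge c_0\text{ for all }r\le1\}.
\]

For $\rho<1/(12N)$ let $P$ be a maximal $\rho$--separated subset of $S$. The balls $B(p,\rho/2)$, $p\in P$, are disjoint, and by (F2) each carries perimeter $\gtrsim\rho^3$ of $E_\infty$. So $\#P\lesssim\rho^{-3}$. Call $p\in P$ \emph{flat} if $\alpha_{E_\infty}(p,12N\rho)<\delta$. If $p$ is not flat, then $\alpha_{E_\infty}(\cdot,24N\rho)\ge\delta/16$ on $B(p,\rho/2)$. By (F3), $\alpha_{E_\infty}(q,r)\to0$ as $r\to0$ for $|\partial E_\infty|$--almost every $q$. We can therefore fix $\rho$ so small that at most $\delta\rho^{-3}$ points of $P$ are not flat.

For all large $k$ the following hold, by \eqref{eq:limit} and the convergence $E_k\to E_\infty$:
\begin{itemize}
\item the balls $B(p,2\rho)$, $p\in P$, cover $\partial E_k\cap B(0,3)$;
\item $\partial E_k$ meets $B(p,\rho)$ for each $p\in P$;
\item $\alpha_{E_k}(p,12N\rho)<\delta$ for each flat $p$.
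\end{itemize}

Let $p$ be flat. By \eqref{eq:cacc}, there is a unit vector $e$ with $\mu_{E_k,e}(B(p,6N\rho))\lesssim\delta\rho^3$. If $\delta$ is small, we may translate and rotate, and then apply Proposition~\ref{prop:approx} with $R=6\rho$. The resulting balls satisfy $\sum r_i^3\lesssim\delta\rho^3$, and in particular $r_i\le1$. Lemma~\ref{lem:compare}, \eqref{eq:graph-local} and \eqref{eq:Mk} give
\[
J_k(E_k;T(B(p,2\rho)))\lesssim\rho^3+\delta M_k\rho^3 .
\]
If $p$ is not flat, the same quantity is at most $8M_k\rho^3$ by \eqref{eq:Mk}.

If $(q,r)\in T(B(0,1))$, $r\le\rho$ and $\alpha_{E_k}(q,r)>0$, then $B(q,r)$ meets $\partial E_k$. So $(q,r)\in T(B(p,2\rho))$ for some $p\in P$. The scales $r>\rho$ contribute $\lesssim\rho^{-1}$. Summing over $P$, we find
\[
M_k\le C\rho^{-1}+C\delta M_k
\]
for all large $k$ in the subsequence, with $C$ universal. If $C\delta\le\frac12$, this contradicts $M_k\to\infty$.
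\end{proof}

From now on $\delta$ is the constant of Proposition~\ref{prop:carleson}.

\begin{cor}\label{cor:minimal}
If $E$ is $\delta$--minimal up to scale $\infty$, then $J(E)\lesssim\mu_E(\HH)$.
\end{cor}
\begin{proof}
We may assume that $\mu_E(\HH)<\infty$ and $\partial E\ne\emptyset$. Take $\Gamma$ and $B_i$ from Proposition~\ref{prop:approx} with $R=\infty$. By Lemma~\ref{lem:compare} and Propositions~\ref{prop:graph} and~\ref{prop:carleson},
\[
J(E)\lesssim\int g^2+\sum_ir_i^3\lesssim\mu_E(\HH).\qedhere
\]
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:proof}

Fix $0<\epsilon<1$ and let $A=B(0,1/\epsilon)\times[\epsilon,1/\epsilon]$. For a large universal constant $M$, to be chosen below, consider the functional
\[
\mathcal F(F)=J(F;A)-M\mu_F(\HH)
\]
on sets of locally finite perimeter. It is enough to prove that $\mathcal F\le0$, since we can then let $\epsilon\to0$.

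We first show that $\mathcal F$ has a maximizer. The term $J(\cdot;A)$ is bounded and is continuous under $L^1_{\mathrm{loc}}$ convergence, and $\mathcal F(\emptyset)=0$. So $\mu_F(\HH)$ is bounded along a maximizing sequence. For $0\le\zeta\in C_c^\infty(\HH)$,
\[
\int\zeta\ud|\partial F|=\int\zeta\ud\mu_F-\int_FY\zeta ,
\]
so the perimeters are locally bounded along this sequence. By (F1), there is a maximizer $E$, and $\mu_E(\HH)<\infty$.

Next we show that $E$ is $\delta$--minimal at all scales. Let $B$ be a ball of radius $r$, and let $F$ satisfy $E\sd F\Subset B$ and $\Per(F;B)<\infty$. By \eqref{eq:null}, the maximality of $E$, and Lemma~\ref{lem:compare},
\begin{equation}\label{eq:EL}
\begin{split}
M\big(\Per(E;B)-\Per(F;B)\big)&\le J(E;A)-J(F;A)\\
&\le J(E;A\cap T(B))+Cr^3 .
\end{split}
\end{equation}
Let $C'$ be the implicit constant in Proposition~\ref{prop:carleson}, and take $M\ge(C+C')/\delta$. If $r\le\epsilon/2$, then $A\cap T(B)$ is empty, so \eqref{eq:EL} shows that $E$ is $\delta$--minimal up to scale $\epsilon/2$. If $E$ is $\delta$--minimal up to scale $R$, then by Proposition~\ref{prop:carleson} the right side of \eqref{eq:EL} is at most $(C+C')r^3$ for all $r\le2R$. So $E$ is $\delta$--minimal up to scale $2R$. By induction, $E$ is $\delta$--minimal up to scale $\infty$.

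Corollary~\ref{cor:minimal} now gives $J(E;A)\le C''\mu_E(\HH)$ with $C''$ universal. If we also take $M\ge C''$, then $\max\mathcal F=\mathcal F(E)\le0$. This proves Proposition~\ref{prop:main}, and with it Theorems~\ref{thm:main} and~\ref{thm:condB} and the estimate \eqref{eq:graphs}. \qed

\section{Sharpness of the dependence on $L$}\label{sec:sharp}

It remains to prove the last assertion of Theorem~\ref{thm:graphs}. We adapt the construction by layers of long bumps from \cite{NY2,CLY2}, stopping it where the intrinsic gradient reaches size about $L$.

Let $\tau=cL$, where $c>0$ is a small universal constant, and fix a nonzero $\psi\in C_c^\infty((0,1)^2)$. For a constant $C_1$ depending only on $\psi$, let $n=\lfloor(2C_1\tau^2)^{-1}\rfloor$. We construct smooth functions $u_0=0,u_1,\dots,u_n$, supported in $(0,1)^2$, such that $g_j=\partial_xu_j+u_j\partial_zu_j$ satisfies
\begin{equation}\label{eq:induction}
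|g_j|\le2\tau,\qquad\int g_j^2\le C_1j\tau^4 .
\end{equation}

Suppose $u_j$ is given, with $j<n$. By \eqref{eq:induction}, the open set $\Omega=(0,1)^2\cap\{|g_j|<\tau\}$ has area at least $\frac12$. Let $\rho=\rho_j$ be small. For each $x_Q\in(\rho/\tau)\Z$ and $z_Q\in3\rho^2\Z$, let $\gamma_Q$ solve $\gamma_Q'=u_j(x,\gamma_Q)$ with $\gamma_Q(x_Q)=z_Q$, and put
\[
Q=\{0<x-x_Q<\rho/\tau,\ \ 0<z-\gamma_Q(x)<\rho^2\}.
\]
Since $u_j$ is smooth, consecutive curves in each column stay $(3+o(1))\rho^2$ apart as $\rho\to0$. So for small $\rho$ the regions $Q$ are disjoint, and those contained in $\Omega$ have total area at least $\frac1{10}$. Set $u_{j+1}=u_j+\phi_j$, where
\[
\phi_j(x,z)=\sum_{Q\subset\Omega}\tau\rho\,\psi\Big(\frac{\tau(x-x_Q)}\rho,\frac{z-\gamma_Q(x)}{\rho^2}\Big).
\]
On each $Q\subset\Omega$ we have $u_j-\gamma_Q'=O(\rho^2)$, and therefore
\[
g_{j+1}=g_j+\tau^2(\partial_1\psi+\psi\,\partial_2\psi)+O(\rho),
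\]
where the $O$--terms may depend on $u_j$ and $\tau$. The middle term has integral zero over $Q$, and $g_j$ varies by $O(\rho)$ on $Q$. Elsewhere $g_{j+1}=g_j$. Hence $\int g_{j+1}^2\le\int g_j^2+C\tau^4+O(\rho)$. So \eqref{eq:induction} holds for $j+1$ if $C_1=C+1$ and $\rho$ is small.

Let $u=u_n$ and $\Gamma=\{y=u\}$. We have $|D_h\phi_j|\lesssim\tau\min\{\rho_j,|h|/\rho_j\}$. Because of the gaps between the regions $Q$, we also have $\|D_{\rho_j^2}\phi_j\|_1\ge\|\phi_j\|_1\gtrsim\tau\rho_j$. Choose each $\rho_j$ much smaller than $\rho_{j-1}$ and than $\tau/\|\partial_zu_j\|_\infty$. Then
\begin{equation}\label{eq:layers}
|D_hu|\lesssim\tau|h|^{1/2},\qquad\|D_{\rho_j^2}u\|_1\gtrsim\tau\rho_j\quad(0\le j<n).
\end{equation}

To check that $\Gamma$ is $L$--intrinsic Lipschitz, translate any point of $\Gamma$ to the origin. This preserves the bounds on $g_n$ and $D_hu$. The solution of $\gamma'=u(x,\gamma)$, $\gamma(0)=0$, has $|\gamma''|\le2\tau$ and $\gamma'(0)=0$. So for $q=(x,u(x,z),z)$,
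\[
|y(q)|\le|\gamma'(x)|+C\tau|z-\gamma(x)|^{1/2}\lesssim\tau(|x|+|z|^{1/2})\lesssim\tau\|q\| .
\]
This is at most $L\|q\|$ if $c$ is small.

Finally, we use \cite[Lemma 3.3]{CLY3}: on a $\frac12$--intrinsic Lipschitz graph,
\[
\inf_l\,r^{-4}\int_{\Pi(B(q,r))}|u-l|\lesssim\beta_{1,\Gamma}(q,Cr)\qquad(q\in\Gamma,\ r>0),
\]
where $l$ runs over affine functions of $x$. Take $r=4\rho_j$. Since $D_hl=0$, this gives
\[
\int_{\Gamma\cap B(q,2\rho_j)}|D_{\rho_j^2}u|\ud\sigma\lesssim\rho_j^4\,\beta_{1,\Gamma}(q,s)\qquad\text{for }4C\rho_j\le s\le8C\rho_j .
\]
Integrate over $q\in\Gamma\cap B(0,R)$, where $R$ is a large universal constant. By \eqref{eq:layers}, Ahlfors regularity and H\"older's inequality, $\int_{\Gamma\cap B(0,R)}\beta_{1,\Gamma}(q,s)^4\ud\cH^3(q)\gtrsim\tau^4$ for each such $s$. The $n$ ranges of $s$ are disjoint, so
\[
\int_{\Gamma\cap B(0,R)}\int_0^R\beta_{1,\Gamma}(q,s)^4\,\frac{\mathrm{d}s}s\ud\cH^3(q)\gtrsim n\tau^4\gtrsim L^2R^3 .
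\]
This completes the proof of Theorem~\ref{thm:graphs}. \qed

\end{document}
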